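\documentclass{amsproc}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\ad}{\operatorname{ad}}

\begin{document}

\title[Finite type invariants in positive characteristic]{Finite type invariants of knots and links\\ in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Kontsevich integral and the configuration space integrals show that every rational weight system comes from a finite type invariant of links. We prove that this fundamental theorem fails in every positive characteristic. For each prime $p$, we construct a relation of degree $p^3+p$ among singular four-component links that does not follow from the one-term and four-term relations, even modulo $p$. Hence the groups of chord diagrams have torsion of every prime order, and a universal finite type invariant of links exists over a commutative ring only if this ring is a $\QQ$-algebra.

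For knots, we use three-loop diagrams with hair to construct weight systems that detect the orientation, modulo every odd prime. We also prove that the fundamental theorem for knots modulo $p$ is equivalent to the absence of $p$-torsion. Thus, either it fails at every odd prime, or some rational finite type invariant distinguishes a knot from its inverse.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Vassiliev introduced finite type invariants of knots in 1990 \cite{Va}. Such an invariant has a leading term, which is a weight system on chord diagrams. The fundamental theorem of the subject, due to Kontsevich \cite{Ko,BN}, asserts that every rational weight system is a leading term, for knots and for links. A second proof counts configurations of graphs. It comes from work of Bott, Taubes \cite{BT}, Altsch\"uler, Freidel \cite{AF}, Poirier \cite{Po} and others, see \cite{Les3}.

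The resulting universal invariants have an expansion by the number of loops. Garoufalidis and Kricker \cite{GK} lifted the Kontsevich integral of a knot to a series of graphs with beads, and Lescop \cite{Les1,Les2} obtained such a series from equivariant intersections in configuration spaces. One returns to ordinary diagrams by the hair map, which replaces a bead by the exponential of a leg.

All these constructions have denominators, which come from averaging intersection numbers, from associators, or from exponentials. Whether the fundamental theorem itself needs denominators has been asked since its early days, see Bar-Natan, Stoimenow \cite{BS} and Ohtsuki's problem list \cite[Chapters 2 and 3]{Oh}. For braids it does not, by Hutchings \cite{Hu} and Papadima \cite{Pa}. Le \cite{Le} and Alekseev, Podkopaeva, \v{S}evera \cite{APS} showed that a given prime is not needed in small degrees. Related questions in embedding calculus are studied in \cite{BCKS,BH}. In the opposite direction, computer calculations of Dogolazky, Kneissler and Stanford revealed $2$-torsion and a failure modulo $2$ for two-strand string links \cite{St}. We know of no earlier counterexample for closed links, or at an odd prime.

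A second old question is whether a chord diagram on one circle is equivalent to its reverse \cite{BN,Ku}. Over $\QQ$, this holds up to degree $12$ by Kneissler \cite{Kn}, and for the three-loop part by Moskovich and Ohtsuki \cite{MO}.

\subsection{Introduction to the results}

Let $\CL(\ell)$ be the free abelian group on the isotopy classes of oriented links of $S^3$ with $\ell$ numbered components. Let $\CL_n(\ell)$ be the subgroup spanned by the singular links with $n$ double points, where a double point means a positive crossing minus a negative one. Let $\CA_n(\ell)$ be the abelian group generated by the diagrams of $n$ chords on $\ell$ oriented circles, modulo the four-term relation (4T) and the one-term relation (1T). Realising a diagram by a singular link defines a surjection
$$\pi_n\colon \CA_n(\ell)\longrightarrow \CL_n(\ell)/\CL_{n+1}(\ell).$$
Kontsevich's theorem says that the kernel of $\pi_n$ is finite.

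A \emph{weight system} of degree $n$ is a homomorphism $w$ from $\CA_n(\ell)$ to an abelian group $G$. It \emph{integrates over} $G$ if $w=v\circ\pi_n$ for some homomorphism $v\colon\CL(\ell)/\CL_{n+1}(\ell)\to G$. Here is our main result.

\begin{theorem}\label{thmlink}
Let $p$ be a prime number and let $n=p^3+p$. The kernel of $\pi_n\colon\CA_n(4)\to\CL_n(4)/\CL_{n+1}(4)$ is not contained in $p\,\CA_n(4)$.
\end{theorem}

A \emph{universal finite type invariant} over a commutative ring $\Lambda$ is a sequence of homomorphisms $\CL(\ell)\to\CA_n(\ell)\otimes\Lambda$, where the $n$th one maps each singular link with $n$ double points to its chord diagram.

\begin{corollary}\label{corlink}
Consider links with four components.
\begin{enumerate}
\item For every prime $p$, some weight system with values in $\FF_p$ does not integrate over $\FF_p$, nor over any abelian group that contains $\FF_p$.
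\item For every prime $p$, the group $\CA_{p^3+p}(4)$ has an element of order $p$.
\item A universal finite type invariant over $\Lambda$ exists if and only if $\Lambda$ is a $\QQ$-algebra.
\end{enumerate}
\end{corollary}

\begin{proof}
Take $x\in\ker\pi_n$ outside $p\,\CA_n(4)$. A weight system modulo $p$ that is nonzero on $x$ proves (1). The order of $x$ is finite by Kontsevich's theorem, and it cannot be prime to $p$. This proves (2). If a universal invariant exists over $\Lambda$, then $x\otimes1=0$ in $\CA_n(4)\otimes\Lambda$, so that $\Lambda/p\Lambda=0$ for every $p$. The converse is Kontsevich's theorem.
\end{proof}

The relation of Theorem~\ref{thmlink} comes from the first denominator $p$ of the logarithm that converts a bead into a leg. Two Gaudin Hamiltonians \cite{Ga} commute in the algebra of horizontal chord diagrams. We lift them to the group ring of the pure braid group. Because of this denominator, the commutator of the lifts has a leading term of degree $p+1$. Commutators vanish when braids are closed, and this gives the relation. We detect it with modules over the Weyl algebra on which the $p$th powers act nontrivially.

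In the second part of the article, we consider knots. Set $\CA_n=\CA_n(1)$, and let $D\mapsto\overline D$ be the involution that reverses the orientation of the circle.

\begin{theorem}\label{thmor}
Let $p$ be an odd prime and let $n=3p^3-p^2-p-2$. There is a chord diagram $D$ such that $D\neq\overline D$ in $\CA_n\otimes\FF_p$. In particular, some diagram with $67$ chords is not equivalent to its reverse over $\ZZ$.
\end{theorem}

\begin{theorem}\label{thmtor}
Let $p$ be a prime. All the weight systems $\CA_n\to\FF_p$, for all $n$, integrate over $\FF_p$ if and only if none of the groups $\CA_n$ has $p$-torsion.
\end{theorem}

\begin{corollary}\label{corknot}
At least one of the following assertions is true.
\begin{enumerate}
\item Some rational finite type invariant distinguishes a knot from its inverse.
\item For every odd prime $p$, the group $\CA_{3p^3-p^2-p-2}$ has $p$-torsion, and some $\FF_p$-valued weight system for knots does not integrate over $\FF_p$.
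\end{enumerate}
\end{corollary}

\begin{proof}
If (1) is false, then $D-\overline D$ has finite order for every $D$, by Kontsevich's theorem. For the diagram of Theorem~\ref{thmor}, this order is divisible by $p$. Now apply Theorem~\ref{thmtor}.
\end{proof}

Thus, the conjecture that the $\CA_n$ are torsion free and the conjecture that the Kontsevich integral ignores the orientation of knots, which both appear in \cite{Oh}, are incompatible. We do not decide which assertion of Corollary~\ref{corknot} holds. The failure of the fundamental theorem is proved unconditionally for links only.

Theorems~\ref{thmlink}, \ref{thmor} and \ref{thmtor} are proved in Sections~\ref{seclink}, \ref{secor} and \ref{sector}, respectively. These sections are independent of each other.

\subsection{Conventions}\label{subconv}

We use the following standard facts \cite{BN,CDM}. Their proofs involve no division.

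Cutting the first circle identifies $\CA_n(\ell)$ with the corresponding group of diagrams on one line and $\ell-1$ circles. Indeed, the sum of the 4T relations that move one end of a chord across both ends of every other chord telescopes. It shows that this end can be moved from one extremity of the line to the other.

Let $\fg$ be a Lie algebra, free of finite rank over a commutative ring, with a symmetric invariant tensor $\Omega\in\fg\otimes\fg$. Attach a $\fg$-module, free of finite rank, to each of the uncut circles. Put $\Omega$ on each chord, multiply along the line, and take traces along the circles. The result is a central element of the enveloping algebra $U(\fg)$, and it satisfies 4T.

Assume that $\Omega$ is dual to a nondegenerate invariant form. The STU relation expands a connected Jacobi diagram with legs on the line into an integral combination of chord diagrams. The value of this combination is obtained by putting $\Omega$ on the edges and $\langle[\cdot,\cdot],\cdot\rangle$ on the trivalent vertices.

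\section{Construction of a new relation for links}\label{seclink}

\subsection{On pure braids and associators}

Let $P$ be the pure braid group on four strands, with its standard generators $\sigma_{ij}$, and let $I$ be the augmentation ideal of $\ZZ P$. Let $U$ be the graded ring generated by elements $t_{ij}=t_{ji}$ of degree one, for $i\ne j$ in $\{1,2,3,4\}$, with the relations
$$[t_{ij},t_{kl}]=0,\qquad [t_{ij},t_{ik}+t_{jk}]=0$$
for distinct indices. We use two known results.

\begin{itemize}
\item The ring $U$ is a free abelian group, and $t_{ij}\mapsto\sigma_{ij}-1$ defines an isomorphism from $U$ onto $\bigoplus_n I^n/I^{n+1}$ \cite{FR,Hu,Pa}.
\item There is a rational Drinfeld associator whose part of degree $d$ has no prime greater than $d+1$ in its denominators \cite{APS}.
\end{itemize}

The class in $U_n$ of an element of $I^n$ is called its \emph{symbol}. A monomial of $U_n$ is a horizontal chord diagram, and closing its strands defines $\cl\colon U_n\to\CA_n(4)$, with $\cl(xy)=\cl(yx)$. The closure of an element of $I^n$ with symbol $x$ lies in $\CL_n(4)$, and its class modulo $\CL_{n+1}(4)$ is $\pi_n(\cl(x))$.

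The above associator defines a ring homomorphism $Z$ from $\ZZ P$ to the completion of $U\otimes\QQ$ \cite{Dr}, with
$$Z(\sigma_{ij})=\exp(l_{ij}),\qquad l_{ij}=g_{ij}t_{ij}g_{ij}^{-1}.$$
Here $g_{ij}$ is a product of values of the associator, of their inverses, and of elements $\exp(\pm t_{ab}/2)$. The map $Z$ sends an element of $I^n$ to its symbol plus terms of higher degree.

\begin{lemma}\label{lemlift}
There are elements $\tilde t_{ij}$ of $I\otimes\ZZ_{(p)}$, and rational Lie polynomials $s_{ij}$ of degree $p$ in the $t_{ab}$, such that
$$Z(\tilde t_{ij})=t_{ij}+\frac{(-1)^p}{p}\,t_{ij}^p+s_{ij}+(\text{terms of degree}>p).$$
\end{lemma}

\begin{proof}
The logarithm of each factor of $g_{ij}$ is a Lie series. In degrees at most $p-2$, it is a Lie polynomial with coefficients in $\ZZ_{(p)}$, because the logarithm and the Dynkin projection need no division by $p$ there. So $l_{ij}$ is a Lie series with linear term $t_{ij}$, whose coefficients are in $\ZZ_{(p)}$ up to degree $p-1$. (For $p=2$ there is nothing to check.) By induction on the degree, there are Lie polynomials $L_{ij}$ over $\ZZ_{(p)}$, without linear term, such that
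$$l_{ij}+L_{ij}\big((l_{ab})\big)=t_{ij}+s_{ij}+(\text{terms of degree}>p)$$
for some rational Lie polynomial $s_{ij}$ of degree $p$. Consider the truncated logarithms
$$\tilde l_{ij}=\sum_{r=1}^{p-1}\frac{(-1)^{r-1}}{r}(\sigma_{ij}-1)^r .$$
Up to degree $p$, we have $Z(\tilde l_{ij})=l_{ij}+(-1)^pt_{ij}^p/p$. The last term does not affect brackets up to degree $p$. Therefore $\tilde t_{ij}=\tilde l_{ij}+L_{ij}\big((\tilde l_{ab})\big)$ is suitable.
\end{proof}

\subsection{Definition of the relation}

Let $k$ be an algebraic closure of the field of rational functions over $\FF_p$ in the variables
$$z_1,\dots,z_4,\quad u_1,u_2,u_3,\quad s,\quad \chi_1,\dots,\chi_4,\quad \eta_1,\dots,\eta_4 .$$
Let $\CO$ be the ring of Witt vectors of $k$. It is a discrete valuation ring of characteristic zero with $\CO/p\CO=k$. We lift the variables $z_i$, $u_a$ and $s$ to $\CO$ without changing their names, and we set $z_{ij}=z_i-z_j$.

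The \emph{Gaudin Hamiltonians} are the elements
$$H_i=\sum_{j\ne i}\frac{t_{ij}}{z_{ij}}$$
of $U\otimes\CO$. They commute. Indeed,
$$[H_1,H_2]=\sum_{j=3,4}\Big(\frac1{z_{12}z_{2j}}+\frac1{z_{1j}z_{21}}-\frac1{z_{1j}z_{2j}}\Big)[t_{12},t_{2j}]=0 .$$
Set
\begin{equation}\label{eqkappa}
R_i=\sum_{j\ne i}\frac1{z_{ij}}\Big(\frac{(-1)^p}{p}\,t_{ij}^p+s_{ij}\Big),\qquad \kappa=[H_1,R_2]-[H_2,R_1].
\end{equation}

\begin{proposition}\label{proprel}
The element $\kappa$ belongs to $U_{p+1}\otimes\CO$. For every $m\ge0$, the element $\cl(H_1^m\kappa)$ is in the kernel of $\pi_{m+p+1}\otimes\CO$.
\end{proposition}

\begin{proof}
Set $\tilde H_i=\sum_{j\neq i}\tilde t_{ij}/z_{ij}\in I\otimes\CO$. Its symbol is $H_i$. By Lemma~\ref{lemlift},
$$Z([\tilde H_1,\tilde H_2])=\kappa+(\text{terms of degree}>p+1).$$
Since $U\otimes\CO$ is torsion free, a nonzero symbol of degree at most $p$ would be visible in this expansion. So $[\tilde H_1,\tilde H_2]$ lies in $I^{p+1}\otimes\CO$, and its symbol is $\kappa$. The element
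$$\tilde H_1^m[\tilde H_1,\tilde H_2]=[\tilde H_1,\tilde H_1^m\tilde H_2]$$
has symbol $H_1^m\kappa$. It is a commutator, so its closure is zero.
\end{proof}

It remains to prove that this relation is not trivial modulo $p$.

\subsection{Definition of the weight system}

Define units $c_1,\dots,c_4$ of $\CO$ by
\begin{equation}\label{eqc}
\sum_{i=1}^4\frac{c_i}{T-z_i}=s\,\frac{(T-u_1)(T-u_2)(T-u_3)}{(T-z_1)(T-z_2)(T-z_3)(T-z_4)} .
\end{equation}
Modulo $p$, the elements $s$ and $u_a$ are algebraic over the field generated by the $z_i$ and the $c_i$. Therefore the $z_i$, $c_i$, $\chi_i$ and $\eta_i$ are algebraically independent over $\FF_p$.

Let $\fg$ be the Lie algebra with basis $N,A,B,C,C_1,\dots,C_4$, where $C$ and the $C_i$ are central, and
$$[N,A]=-A,\qquad [N,B]=B,\qquad [A,B]=C .$$
It is the sum of the oscillator algebra and an abelian algebra. The tensor
$$\Omega=N\otimes C+C\otimes N-A\otimes B-B\otimes A+\sum_i c_i\,C_i\otimes C_i$$
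is symmetric and invariant.

Let $M_i=k[y_i]/(y_i^p-\chi_i)$, and let $\partial_i$ act on $M_i$ as $d/dy_i+\eta_i$. Then
$$[\partial_i,y_i]=1,\qquad y_i^p=\chi_i,\qquad \partial_i^p=\eta_i^p,$$
and only the scalars commute with $y_i$ and $\partial_i$. Make $\fg$ act on $M_i$ by
$$N=y_i\partial_i,\quad A=c_i\partial_i,\quad B=y_i,\quad C=c_i,\quad C_j=\delta_{ij}.$$

Attach $M_2$, $M_3$ and $M_4$ to the uncut circles. The central element associated with a diagram $D$ acts on $M_1$ by a scalar $w(D)\in k$. An isolated chord on the $i$th circle acts by $c_i(2y_i\partial_i-\partial_iy_i-y_i\partial_i+1)=0$. So $w$ is a weight system in every degree.

On $M=M_1\otimes M_2\otimes M_3\otimes M_4$, the chord $t_{ij}$ acts by
\begin{equation}\label{eqrho}
(c_jy_i-c_iy_j)(\partial_i-\partial_j).
\end{equation}
For $x\in U\otimes k$, the scalar $w(\cl(x))$ is the partial trace of the action of $x$ over $M_2\otimes M_3\otimes M_4$.

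\begin{lemma}\label{lemtrace}
For $m=p^3-1$, we have $w(\cl(H_1^m))\ne0$.
\end{lemma}

\begin{proof}
This scalar is the coefficient of $1\in M_1$ in the image of $1$ under the partial trace. It is a polynomial in the algebraically independent elements $c_i$, $\chi_i$, $\eta_i$ and $1/z_{1j}$. It is enough to show that it does not vanish when $c_1=1$, $c_2=c_3=c_4=0$, and all the $\chi_i$ and $\eta_i$ are zero.

There, $H_1$ acts by $\sum_{j\ne1}y_j(\partial_j-\partial_1)/z_{1j}$, and $\partial_1$ kills $1\in M_1$. The eigenvalues of $y_j\partial_j$ on $M_j$ are the $p$ elements of $\FF_p$. So we obtain $\sum_{v\in V}v^m$, where $V$ is the three-dimensional $\FF_p$-space spanned by the $1/z_{1j}$. The polynomial $F(T)=\prod_{v\in V}(T-v)$ is additive and separable, so $F'$ is a nonzero constant. Comparing the coefficients of $T^{-p^3}$ in $\sum_v1/(T-v)=F'/F(T)$ gives $\sum_vv^m=F'$.
\end{proof}

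\subsection{On the eigenvectors of the Gaudin Hamiltonians}

Let $E$ be the free $\CO$-module of linear forms in $y_1,\dots,y_4$. With the usual partial derivatives, Formula \eqref{eqrho} defines endomorphisms $\rho(t_{ij})$ of $E$. They satisfy the relations of $U$, since $\Omega$ is invariant over $\CO$. We obtain a homomorphism
$$\rho\colon U\otimes\CO\longrightarrow U(\gl(E)).$$
The Lie algebra $\gl(E)$ is spanned by the $y_i\partial_j$, so it acts on $M$. The action of $U\otimes\CO$ on $M$ factors through $\rho$.

Consider the Bethe vectors
$$\psi_a=\sum_i\frac{y_i}{u_a-z_i}\quad(a=1,2,3),\qquad \psi_4=\sum_iy_i .$$
For $a\le3$, we have
\begin{equation}\label{eqpsi}
(\partial_i-\partial_j)\psi_a=\frac{z_{ij}}{(u_a-z_i)(u_a-z_j)},
\end{equation}
and $\sum_jc_j/(u_a-z_j)=0$ by \eqref{eqc}. Therefore
$$\rho(H_i)\psi_a=\frac1{u_a-z_i}\sum_j\frac{c_jy_i-c_iy_j}{u_a-z_j}=\lambda_{ia}\psi_a,\qquad\text{where }\lambda_{ia}=\frac{c_i}{z_i-u_a}.$$
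The vector $\psi_4$ has the eigenvalue $\lambda_{i4}=0$. Modulo $p$, the elements $\lambda_{11}$, $\lambda_{12}$ and $\lambda_{13}$ are linearly independent over $\FF_p$. In particular, the four eigenvalues of $\rho(H_1)$ are distinct modulo $p$, and the $\psi_a$ form a basis of $E$.

Let $E_{ab}\in\gl(E)$ be the matrix units of this basis, and write $\rho(t_{ij})=\sum_{a,b}\rho(t_{ij})_{ab}E_{ab}$. For $a\ne b$, set
$$\alpha_{i,ab}=\sum_{j\ne i}\frac{\big(\rho(t_{ij})_{ab}\big)^p}{z_{ij}},\qquad
\gamma_{ab}=(\lambda_{1a}-\lambda_{1b})\,\alpha_{2,ab}-(\lambda_{2a}-\lambda_{2b})\,\alpha_{1,ab}.$$

\begin{lemma}\label{lemgamma}
The element $\gamma_{12}$ is not zero modulo $p$.
\end{lemma}

\begin{proof}
Equip $E$ with the unimodular symmetric form $\langle y_i,y_j\rangle=c_i\delta_{ij}$. Then
$$\langle v,\rho(t_{ij})v'\rangle=c_ic_j\big((\partial_i-\partial_j)v\big)\big((\partial_i-\partial_j)v'\big).$$
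So $\rho(H_1)$ is self-adjoint, the $\psi_a$ are orthogonal, and $\nu=\langle\psi_1,\psi_1\rangle$ is a unit. Set
$$\mu_i=\frac{c_i}{(z_i-u_1)(z_i-u_2)}=\frac{s\,(z_i-u_3)}{\prod_{j\ne i}z_{ij}} .$$
By \eqref{eqpsi}, $\rho(t_{ij})_{12}=\mu_i\mu_jz_{ij}^2/\nu$. Moreover, $\lambda_{i1}-\lambda_{i2}=(u_1-u_2)\mu_i$. Hence
$$\gamma_{12}=\frac{(u_1-u_2)\mu_1\mu_2}{\nu^p}\big(\mu_2^{p-1}S_2-\mu_1^{p-1}S_1\big),\qquad\text{where } S_i=\sum_{j\ne i}\mu_j^p\,z_{ij}^{2p-1}.$$
The fraction is a unit. The last factor is a polynomial in $u_3$, which we evaluate modulo $p$ at $u_3=z_2$. There,
$$\mu_1\ne0,\qquad\mu_2=0,\qquad\mu_3=-\frac{s}{z_{13}z_{34}},\qquad\mu_4=\frac{s}{z_{14}z_{34}},$$
so that $S_1=(s/z_{34})^p\,(z_{14}^{p-1}-z_{13}^{p-1})\ne0$.
\end{proof}

\subsection{Proof of nontriviality}

\begin{lemma}\label{lemcentral}
There is a polynomial $f\in k[T]$ with $f(0)=1$ such that
$$\rho\big(f(\ad H_1)\,\kappa\big)=(-1)^p\sum_{a\ne b}\gamma_{ab}E_{ab}^p\quad\text{in } U(\gl(E))\otimes k .$$
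\end{lemma}

\begin{proof}
Grade the free $\CO$-module $U(\gl(E))$ by weights in $\ZZ^4$, where $E_{ab}$ has weight $\varepsilon_a-\varepsilon_b$. The coordinates of every weight $\beta$ add up to zero. On the part of weight $\beta$, the operator $\ad\rho(H_i)$ is the scalar $\beta(H_i)=\sum_a\beta_a\lambda_{ia}$. After inverting $p$, Formula \eqref{eqkappa} gives
\begin{equation}\label{eqweight}
\rho(\kappa)_\beta=\beta(H_1)\,\rho(R_2)_\beta-\beta(H_2)\,\rho(R_1)_\beta .
\end{equation}
The left-hand side is integral by Proposition~\ref{proprel}.

By the independence of $\lambda_{11}$, $\lambda_{12}$ and $\lambda_{13}$, the scalar $\beta(H_1)$ vanishes modulo $p$ exactly when $\beta\in p\ZZ^4$. Choose $f$ with $f(0)=1$ so that it vanishes at the finitely many other values of $\beta(H_1)$ that occur in $\rho(\kappa)$. Then $\rho(f(\ad H_1)\kappa)$ is the reduction of $\sum_{\beta\in p\ZZ^4}\rho(\kappa)_\beta$.

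We have $\rho(\kappa)_0=0$ by \eqref{eqweight}. A nonzero weight $\beta\in p\ZZ^4$ has a coordinate $\beta_a\ge p$ and a coordinate $\beta_b\le-p$. A product of at most $p$ matrix units with such a weight must be $E_{ab}^p$. So only the weights $\beta=p(\varepsilon_a-\varepsilon_b)$ contribute. The elements $\rho(s_{ij})$ are combinations of matrix units, and they have no component of such a weight. Thus
$$\rho(R_i)_\beta=\frac{(-1)^p}{p}\,\alpha_{i,ab}E_{ab}^p,\qquad \beta(H_i)=p\,(\lambda_{ia}-\lambda_{ib}),$$
and \eqref{eqweight} gives $\rho(\kappa)_\beta=(-1)^p\gamma_{ab}E_{ab}^p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmlink}]
The matrix unit $E_{ab}$ acts on $M$ as $\psi_a\psi_b^*$, where the $\psi_b^*$ are the combinations of the $\partial_i$ that are dual to the $\psi_a$. When $a\ne b$, these two factors commute. So $E_{ab}^p$ acts as the scalar $\psi_a^p\,(\psi_b^*)^p$.

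The scalars $\psi_a^p$ are obtained from the $\chi_i$ by an invertible matrix over $\FF_p(z_i,u_a,s)$, and the $(\psi_b^*)^p$ are obtained from the $\eta_i^p$ in the same way. These eight scalars are therefore algebraically independent over that field, which contains the reductions of the $\gamma_{ab}$. By Lemmas~\ref{lemgamma} and \ref{lemcentral}, the element $\kappa'=f(\ad H_1)\kappa$ of $U\otimes k$ acts on $M$ as a nonzero scalar $\zeta$.

Since $f(0)=1$, we have $\kappa'-\kappa=[H_1,x]$ for some $x\in U\otimes k$, so that $\cl(H_1^m\kappa')=\cl(H_1^m\kappa)$. For $m=p^3-1$, Lemma~\ref{lemtrace} gives
$$w(\cl(H_1^m\kappa))=\zeta\,w(\cl(H_1^m))\ne0 .$$
Set $n=m+p+1=p^3+p$. The ring $\CO$ is flat over $\ZZ$, so Proposition~\ref{proprel} shows that $\cl(H_1^m\kappa)\in(\ker\pi_n)\otimes\CO$. Hence $w$ does not vanish on $\ker\pi_n$, while it vanishes on $p\,\CA_n(4)$.
\end{proof}

\section{Construction of weight systems that detect the orientation}\label{secor}

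In this section, $p$ is odd, $q=p^3$, and $k=\FF_q$. We regard $k$ as a three-dimensional space over $\FF_p$, with the alternating $\FF_p$-trilinear form
$$\det(a,b,c)=\begin{vmatrix}a&a^p&a^{p^2}\\ b&b^p&b^{p^2}\\ c&c^p&c^{p^2}\end{vmatrix}.$$

\subsection{On a graded Lie algebra}

Let $R_0$ be the polynomial ring over $k$ with one variable for each set $\{a,b,c\}$ of three distinct nonzero elements of $k$ whose sum is zero. We write these variables, up to sign, as an alternating function $N(a,b,c)$, and we call $a$, $b$, $c$ their \emph{entries}. We set $N(a,b,c)=0$ when an entry is zero or two entries coincide, and $N_{a,b}=N(a,b,-a-b)$. Let $R$ be the quotient of $R_0$ by the elements
$$J(a,b,c,d)=N_{a,b}N_{c,d}+N_{b,c}N_{a,d}+N_{c,a}N_{b,d},$$
where $a,b,c,d$ are nonzero and $a+b+c+d=0$. Note that $J$ is alternating.

Let $\fg$ be the free $R$-module with basis $X$, $C$, $(e_a)_{a\ne0}$. Define an alternating bracket for which $C$ is central,
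$$[X,e_a]=a\,e_a,\qquad [e_a,e_{-a}]=a\,C,\qquad [e_a,e_b]=N_{a,b}\,e_{a+b}\quad\text{if }a+b\ne0 .$$
The symmetric form whose only nonzero values on the basis are $\langle X,C\rangle=\langle e_a,e_{-a}\rangle=1$ is invariant, and $\ad X$ is a derivation. The remaining cases of the Jacobi identity are the relations $J=0$. So $\fg$ is a Lie algebra. It is a double extension in the sense of Medina and Revoy \cite{MR}.

\subsection{A linear form on tetrahedra}

When $a+b+c+d=0$, set
$$T(a,b,c,d)=N_{a,b}\,N_{c,d}\,N_{-c,-b}\,N_{-a,-d}\in R_0 .$$
A monomial of $R_0$ is \emph{tetrahedral} if it equals $\pm T(a,b,c,d)$ for some basis $(a,b,c)$ of $k$ over $\FF_p$.

\begin{lemma}\label{lemphi}
There is a $k$-linear map $\varphi\colon R\to k$ such that $\varphi(T(a,b,c,d))=\det(a,b,c)$ whenever $a+b+c+d=0$.
\end{lemma}

\begin{proof}
Let $(a,b,c)$ be a basis. Choose an affine frame $(x_0,x_1,x_2,x_3)$ with
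$$(a,b,c,d)=(x_0-x_1,\;x_1-x_2,\;x_2-x_3,\;x_3-x_0),$$
and set $n_{ijl}=N(x_i-x_j,x_j-x_l,x_l-x_i)$. Then
$$T(a,b,c,d)=n_{012}\,n_{023}\,n_{321}\,n_{103}$$
is a product over the oriented faces of a simplex. Its twelve entries are the $x_i-x_j$. They are distinct because $p$ is odd.

The product is unchanged by an even permutation of the $x_i$. It is also unchanged by an odd permutation followed by $x_i\mapsto-x_i$, which introduces four signs. These $24$ transformations preserve $\det(a,b,c)$, and they produce $24$ different pairs $(a,b)$.

There is no other way to write this monomial as $\pm T(a,b,c,d)$. Indeed, $(a,b)$ must be one of the $24$ ordered pairs of entries of one factor. Then $c$ is the only entry of the factor containing $a+b$ whose opposite belongs to the factor containing $-b$.

We can therefore define $\varphi$ on $R_0$ by the stated formula on the tetrahedral monomials, and by zero on the others. If $(a,b,c)$ is not a basis, then the entries of $T(a,b,c,d)$ lie in a plane, and both sides of the formula vanish.

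It remains to show that $\varphi(J(a,b,c,d)\,m)=0$ for every monomial $m$. We may assume that one of the three terms is tetrahedral, and, since $J$ is alternating, that this term is $N_{a,b}N_{c,d}\,m$. In its presentation that begins with $(a,b)$, the second factor is the one with the entry $a+b$, namely $\pm N_{c,d}$. After exchanging $c$ and $d$ if necessary, we have $m=\pm N_{-c,-b}N_{-a,-d}$. Then
$$\pm J(a,b,c,d)\,m=T(a,b,c,d)+N_{b,c}N_{a,d}N_{-c,-b}N_{-a,-d}+T(a,c,b,d).$$
The middle term has the entry $a+d$ twice, so it is not tetrahedral. The values of $\varphi$ on the two other terms are opposite.
\end{proof}

\subsection{The dependence on the orientation}

Let $W_0$ be the $U(\fg)$-valued function on chord diagrams of Subsection~\ref{subconv}, and let $\Theta$ be the diagram with one chord. To obtain 1T, add to $\fg$ an orthogonal central element $Y$ with $\langle Y,Y\rangle=1$. The values of the corresponding function are polynomials in $Y^2$ over the center of $U(\fg)$. Replacing $Y^2$ by $-W_0(\Theta)$ gives a weight system $W\colon\CA_n\to U(\fg)$. It coincides with $W_0$ on the connected Jacobi diagrams that have a trivalent vertex, since $Y$ is central.

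Reversing the line reverses a product with an even number of factors. So $W(\overline D)=S(W(D))$, where $S$ is the antipode of $U(\fg)$.

\begin{proof}[Proof of Theorem~\ref{thmor}]
Set
$$m_1=q-2,\qquad m_2=q-1-p,\qquad m_3=q-1-p^2 .$$
The sum $m=m_1+m_2+m_3=3p^3-p^2-p-4$ is odd. Take the complete graph on four vertices, and choose a cycle of length four in it. Put $m_1$, $m_2$ and $m_3$ legs on three consecutive edges of this cycle, and attach these legs to the line in any order. This three-loop Jacobi diagram expands into an element $\Gamma$ of $\CA_n$, where $n=m+2$.

Since $\fg$ is free over $R$, the algebra $U(\fg)$ has a Poincar\'e--Birkhoff--Witt basis. For $D\in\CA_n$, let $w(D)\in k$ be the image under $\varphi$ of the coefficient of $C^m$ in $W(D)$. The element $W(\Gamma)$ has filtration degree at most $m$, so $w(\Gamma)$ only depends on its class in the $m$th symmetric power of $\fg$. The antipode acts on this power by $(-1)^m$. Hence $w(\overline\Gamma)=-w(\Gamma)$.

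The coefficient of $C^m$ in $W(\Gamma)$ is obtained by pairing every leg with $X$. Each leg then acts on its edge as $\pm\ad X$. A vertex that receives $C$ contributes zero, so only the terms $e_a\otimes e_{-a}$ of $\Omega$ contribute. Thus, this coefficient is
$$\pm\sum_{a+b+c+d=0}T(a,b,c,d)\,a^{m_1}b^{m_2}c^{m_3}.$$
By Lemma~\ref{lemphi},
$$w(\Gamma)=\pm\sum_{a,b,c\in k}\det(a,b,c)\,a^{m_1}b^{m_2}c^{m_3}.$$
For $j>0$, the sum $\sum_{a\in k}a^j$ equals $-1$ if $q-1$ divides $j$, and it vanishes otherwise. So only the term $ab^pc^{p^2}$ of the determinant contributes, and $w(\Gamma)=\pm1$. Therefore $w(\Gamma)\ne w(\overline\Gamma)$, and some chord diagram $D$ in the expansion $\Gamma$ satisfies $w(D)\ne w(\overline D)$.
\end{proof}

\section{Torsion and integration for knots}\label{sector}

Set $\CK=\CL(1)$ and $\CK_n=\CL_n(1)$. The connected sum makes $\CK$ a torsion-free commutative ring, with $\CK_m\CK_n\subset\CK_{m+n}$. It also makes $\CA=\bigoplus_n\CA_n$ a ring, and the maps $\pi_n$ are multiplicative. Fix a prime $p$.

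\subsection{On a Frobenius lift}

Let $\Phi$ be the ring endomorphism of $\CK$ that maps a knot to the connected sum of $p$ copies of it. For $x\in\CK$, we have $\Phi(x)\equiv x^p$ modulo $p$. Set $\delta(x)=(\Phi(x)-x^p)/p$.

\begin{lemma}\label{lemdelta}
We have $\delta(\CK_N)\subset\CK_N$ for every $N\geq 1$.
\end{lemma}

\begin{proof}
The element $\delta(x+y)-\delta(x)-\delta(y)$ belongs to the ideal generated by $xy$. So it is enough to treat a singular knot $x$ with $N$ double points.

Take $p$ copies of $x$. For $S\subset\{1,\dots,N\}\times\ZZ/p$, let $x_S$ be their connected sum, where the $i$th double point of the $j$th copy is kept if $(i,j)\in S$, and is made negative otherwise. Write each positive crossing as a negative crossing plus a double point. This gives $\Phi(x)=\sum_Sx_S$, where $S$ runs over the subsets that project onto $\{1,\dots,N\}$. All these $x_S$ are in $\CK_N$, and the full subset gives $x^p$. The group $\ZZ/p$ acts freely on the other subsets in the sum, without changing $x_S$. Hence $\Phi(x)-x^p\in p\,\CK_N$.
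\end{proof}

The next lemma is the standard observation that a Frobenius lift kills the $p$-torsion of a $\delta$-ring, see \cite[Section 2]{BhS}.

\begin{lemma}\label{lemnil}
If $p^ex\in\CK_N$, then $x^{p^e}\in p\,\CK+\CK_N$.
\end{lemma}

\begin{proof}
If $py\in\CK_N$, then $\Phi(y)=\delta(py)+p^{p-1}y^p$ belongs to $\CK_N$. Applying this $e$ times gives $\Phi^e(x)\in\CK_N$, and $\Phi^e(x)\equiv x^{p^e}$ modulo $p$.
\end{proof}

\subsection{Proof of Theorem~\ref{thmtor}}

All the weight systems modulo $p$ integrate over $\FF_p$ if and only if all the maps
\begin{equation}\label{eqinj}
\CA_n\otimes\FF_p\longrightarrow\CK/(p\,\CK+\CK_{n+1})
\end{equation}
are injective.

Assume that the $\CA_n$ have no $p$-torsion. By Kontsevich's theorem, the maps $\pi_n\otimes\ZZ_{(p)}$ are isomorphisms of free modules. So the filtration of $(\CK/\CK_{n+1})\otimes\ZZ_{(p)}$ splits, and the maps \eqref{eqinj} are injective.

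Conversely, assume that they are injective. This has two consequences.

\smallskip
(a) \emph{If $px\in\CK_N$ and $N'\ge N$, then there is $x'\in x+\CK_N$ with $px'\in\CK_{N'}$.}

Indeed, the injectivity in degree $N$ gives $px\in p\,\CK_N+\CK_{N+1}$, and we iterate.

\smallskip
(b) \emph{If $p^ex\in\CK_{Np^e}$, then $x\in px'+\CK_N$ for some $x'$ with $p^{e+1}x'\in\CK_N$.}

Indeed, the graded ring associated with $\CK/p\,\CK$ is $\CA\otimes\FF_p$. It has no zero divisors, by the appendix. So Lemma~\ref{lemnil} implies that $x\in p\,\CK+\CK_N$. Multiplying $x-px'\in\CK_N$ by $p^e$ gives the condition on $x'$.

\smallskip
Now let $px\in\CK_N$, and let $j\ge1$. Apply (a) with $N'=Np^{1+2+\dots+j}$, and then apply (b) with $e=1,\dots,j$ successively. We obtain $x\in p^j\CK+\CK_N$. The class of $x$ in the finitely generated group $\CK/\CK_N$ is thus killed by $p$ and divisible by every power of $p$. So it vanishes, and $\CK/\CK_N$ has no $p$-torsion.

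If some $\CA_n$ had $p$-torsion, it would contain an element outside $p\,\CA_n$ whose order is a power of $p$. The image of this element in $\CK/\CK_{n+1}$ would vanish, which contradicts the injectivity of \eqref{eqinj}. \qed

\section*{Appendix: The algebra of chord diagrams has no zero divisors}

Let $F$ be a field, let $A=\CA\otimes F$, and let $A_+$ be its part of positive degree. We prove that $A$ has no zero divisors. In characteristic zero, this is usually deduced from the Milnor--Moore theorem.

We draw the diagrams on a line, so that their product is the concatenation $\sharp$. For a set $B$ of chords of a diagram $D$, let $D_B$ be the diagram made of these chords. Define an element of the symmetric algebra of the vector space $A_+$ by
$$\Pi(D)=\sum_{\{B_1,\dots,B_r\}}D_{B_1}\cdots D_{B_r}\in\operatorname{Sym}(A_+),$$
where the sum runs over the unordered partitions of the set of chords.

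The map $\Pi$ respects 1T, because an isolated chord remains isolated in its block. A 4T relation involves two special chords. When they are in the same block, the four terms form a 4T relation in this block. Otherwise they cancel in pairs. So $\Pi$ is a linear map on $A$. It is injective, because its part of polynomial degree at most one is the identity of $F\oplus A_+$.

A partition of the chords of $D\sharp D'$ consists of a partition for $D$, a partition for $D'$, and a partial matching between their blocks. Hence $\Pi(x\sharp y)=\Pi(x)\star\Pi(y)$, where $(a_1\cdots a_r)\star(b_1\cdots b_s)$ is the sum, over the partial matchings, of the monomials obtained by replacing each matched pair $a_i,b_j$ by the single factor $a_i\sharp b_j$. The empty matching gives the ordinary product, and the others give terms of smaller polynomial degree.

If $x$ and $y$ are nonzero, the product of the highest-degree parts of $\Pi(x)$ and $\Pi(y)$ is nonzero in the polynomial ring $\operatorname{Sym}(A_+)$. It is the highest-degree part of $\Pi(x\sharp y)$. Therefore $x\sharp y\ne0$.

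\begin{thebibliography}{BCKS}

\bibitem[APS]{APS} A. Alekseev, M. Podkopaeva and P. \v{S}evera, \emph{On rational Drinfeld associators}, Selecta Math. \textbf{17} (2011).

\bibitem[AF]{AF} D. Altsch\"uler and L. Freidel, \emph{Vassiliev knot invariants and Chern--Simons perturbation theory to all orders}, Comm. Math. Phys. \textbf{187} (1997).

\bibitem[BN]{BN} D. Bar-Natan, \emph{On the Vassiliev knot invariants}, Topology \textbf{34} (1995).

\bibitem[BS]{BS} D. Bar-Natan and A. Stoimenow, \emph{The fundamental theorem of Vassiliev invariants}, Geometry and physics (Aarhus, 1995), Dekker, 1997.

\bibitem[BhS]{BhS} B. Bhatt and P. Scholze, \emph{Prisms and prismatic cohomology}, Ann. of Math. \textbf{196} (2022).

\bibitem[BH]{BH} P. Boavida de Brito and G. Horel, \emph{Galois symmetries of knot spaces}, Compos. Math. \textbf{157} (2021).

\bibitem[BT]{BT} R. Bott and C. Taubes, \emph{On the self-linking of knots}, J. Math. Phys. \textbf{35} (1994).

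\bibitem[BCKS]{BCKS} R. Budney, J. Conant, R. Koytcheff and D. Sinha, \emph{Embedding calculus knot invariants are of finite type}, Algebr. Geom. Topol. \textbf{17} (2017).

\bibitem[CDM]{CDM} S. Chmutov, S. Duzhin and J. Mostovoy, \emph{Introduction to Vassiliev knot invariants}, Cambridge University Press, 2012.

\bibitem[Dr]{Dr} V. Drinfeld, \emph{On quasitriangular quasi-Hopf algebras and a group closely connected with $\mathrm{Gal}(\overline{\QQ}/\QQ)$}, Leningrad Math. J. \textbf{2} (1991).

\bibitem[FR]{FR} M. Falk and R. Randell, \emph{The lower central series of a fiber-type arrangement}, Invent. Math. \textbf{82} (1985).

\bibitem[GK]{GK} S. Garoufalidis and A. Kricker, \emph{A rational noncommutative invariant of boundary links}, Geom. Topol. \textbf{8} (2004).

\bibitem[Ga]{Ga} M. Gaudin, \emph{Diagonalisation d'une classe d'hamiltoniens de spin}, J. Physique \textbf{37} (1976).

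\bibitem[Hu]{Hu} M. Hutchings, \emph{Integration of singular braid invariants and graph cohomology}, Trans. Amer. Math. Soc. \textbf{350} (1998).

\bibitem[Kn]{Kn} J. Kneissler, \emph{The number of primitive Vassiliev invariants up to degree 12}, arXiv:q-alg/9706022.

\bibitem[Ko]{Ko} M. Kontsevich, \emph{Vassiliev's knot invariants}, Adv. Soviet Math. \textbf{16} (1993).

\bibitem[Ku]{Ku} G. Kuperberg, \emph{Detecting knot invertibility}, J. Knot Theory Ramifications \textbf{5} (1996).

\bibitem[Le]{Le} T. T. Q. Le, \emph{On denominators of the Kontsevich integral and the universal perturbative invariant of $3$-manifolds}, Invent. Math. \textbf{135} (1999).

\bibitem[Les1]{Les1} C. Lescop, \emph{Invariants of knots and $3$-manifolds derived from the equivariant linking pairing}, Chern--Simons gauge theory: 20 years after, AMS/IP Stud. Adv. Math. \textbf{50}, 2011.

\bibitem[Les2]{Les2} C. Lescop, \emph{A universal equivariant finite type knot invariant defined from configuration space integrals}, arXiv:1306.1705.

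\bibitem[Les3]{Les3} C. Lescop, \emph{Invariants of links and $3$-manifolds from graph configurations}, arXiv:2001.09929.

\bibitem[MR]{MR} A. Medina and P. Revoy, \emph{Alg\`ebres de Lie et produit scalaire invariant}, Ann. Sci. \'Ecole Norm. Sup. \textbf{18} (1985).

\bibitem[MO]{MO} D. Moskovich and T. Ohtsuki, \emph{Vanishing of $3$-loop Jacobi diagrams of odd degree}, J. Combin. Theory Ser. A \textbf{114} (2007).

\bibitem[Oh]{Oh} T. Ohtsuki (ed.), \emph{Problems on invariants of knots and $3$-manifolds}, Geom. Topol. Monogr. \textbf{4} (2002).

\bibitem[Pa]{Pa} \c{S}. Papadima, \emph{The universal finite-type invariant for braids, with integer coefficients}, Topology Appl. \textbf{118} (2002).

\bibitem[Po]{Po} S. Poirier, \emph{The configuration space integral for links in $\mathbb{R}^3$}, Algebr. Geom. Topol. \textbf{2} (2002).

\bibitem[St]{St} T. Stanford, \emph{Some computational results on mod $2$ finite-type invariants of knots and string links}, Geom. Topol. Monogr. \textbf{4} (2002).

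\bibitem[Va]{Va} V. Vassiliev, \emph{Cohomology of knot spaces}, Adv. Soviet Math. \textbf{1} (1990).

\end{thebibliography}

\end{document}
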